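\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\bdy}{\partial}
\newcommand{\cover}[1]{\widetilde{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restateA}{Theorem~\ref{Thm:Examples}}
\newtheorem*{restateB}{Theorem~\ref{Thm:Obstruction}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[No $\RR$--covered foliation]{Foliated hyperbolic manifolds with no $\RR$--covered foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give closed hyperbolic three-manifolds that have taut foliations but have no $\RR$--covered foliation.
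This answers a question of Calegari.
The obstruction is a pair of pants whose cuffs all wind, in the same direction, about a single knot.
\end{abstract}

\maketitle

\section{Introduction}

Lift a taut foliation of a closed three-manifold to the universal cover.
By work of Novikov~\cite{Novikov65}, the resulting space of leaves is a simply connected one-manifold, which need not be Hausdorff.
When it is a line, the foliation is called \emph{$\RR$--covered}.
Fibrations over the circle are examples, as are Thurston's slitherings~\cite{Thurston97}.
These are the best understood taut foliations.
When co-orientable, they make the fundamental group left-orderable~\cite{BRW05}.
If the manifold is also hyperbolic, then Calegari~\cite{Calegari00} and Fenley~\cite{Fenley02} provide a regulating pseudo-Anosov flow.

So it is natural to hope that a manifold with a taut foliation also has an $\RR$--covered one.
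Brittenham~\cite{Brittenham02} shows that this fails for certain graph manifolds.
Calegari~\cite[Section~8]{Calegari03} asks whether it holds for atoroidal manifolds; see also the introduction of~\cite{Zhao26}.
We prove that it does not.

\begin{restateA}
For every $n \geq 1$ there are infinitely many closed orientable hyperbolic three-manifolds, with first Betti number $n$, that admit a co-orientable taut foliation but admit no $\RR$--covered foliation.
\end{restateA}

No smoothness or co-orientability is assumed of the foliations that we exclude.
Since these manifolds have positive first Betti number, their fundamental groups are left-orderable~\cite{BRW05}.
Thus the obstruction is not the absence of actions on the line.
It comes instead from an embedded two-complex.

\begin{restateB}
Let $M$ be a closed, connected, oriented three-manifold.
Suppose that $\gamma$ is a knot in $M$, and that $P$ is a non-abelian $k$--fold pair of pants on $\gamma$, where $k \geq 7$.
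Then $M$ has no co-orientable $\RR$--covered foliation.
\end{restateB}

Here \emph{$k$--fold} means that each cuff of $P$ runs $k$ times along $\gamma$, in the positive direction.
\emph{Non-abelian} refers to the image of $\pi_1(P)$ in $\pi_1(M)$.
See Definition~\ref{Def:Pants}.

Novikov studies a loop by pulling a foliation back to a disk that the loop bounds.
Schleimer and Segerman~\cite{SchleimerSegerman20} do the same with a taut ideal triangulation, and so prove that vertical and normal loops are essential.
Following their lead, we pull the foliation back to $P$ and study the bigons that appear along the boundary.
It is fairly easy to show that $\gamma$ can neither be transverse to the foliation nor lie in a leaf.
The delicate case is when $\gamma$ has maxima and minima that cannot be cancelled.
Then $P$ contains a long band which matches the maxima of $\gamma$ against themselves, in reverse order.
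From this we find a leaf invariant under $\pi_1(P)$, contradicting a theorem of Lyndon and Sch\"utzenberger.

Contact Anosov flows have $\RR$--covered weak foliations~\cite{Barbot01}.
So we also have the following.

\begin{corollary}
The manifolds of Theorem~\ref{Thm:Examples} do not slither around the circle.
They have no $\RR$--covered Anosov flow and, in particular, no contact Anosov flow. \qed
\end{corollary}

We leave two questions open.
We do not know whether our manifolds have foliations with one-sided branching.
Also, we do not produce a rational homology sphere with the properties in Theorem~\ref{Thm:Examples}.

\subsection*{Previous work}
Brittenham's examples~\cite{Brittenham02} rely on their Seifert pieces.
Roberts, Shareshian, and Stein~\cite{RSS03} give hyperbolic manifolds with no Reebless foliation at all.
They do so by ruling out actions on leaf spaces, a method which is not available here.

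Our cancellation of maxima against minima is a version of Gabai's thin position argument~\cite[Section~4]{Gabai87}.
The use of long families of parallel arcs goes back to Gordon and Litherland~\cite{GordonLitherland84}.
A foliation with dense leaves offers no width to minimise.
In its place we use the chains of tunnels of Section~\ref{Sec:Bigons}.

\section{Background}
\label{Sec:Background}

Throughout, $M$ is a closed, connected, oriented three-manifold and $\Gamma = \pi_1(M)$.
Foliations have codimension one and are only assumed to be continuous.
See Solodov~\cite{Solodov82} for general position, and for Novikov's theorem, in this setting.

A Reebless foliation $\calF$ of $M$ is \emph{$\RR$--covered} if the leaf space of its lift to the universal cover $\cover{M}$ is homeomorphic to $\RR$.
Until Section~\ref{Sec:Examples} we suppose that $\calF$ is such a foliation, and is co-oriented.
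We call the quotient map $h \colon \cover{M} \to \RR$ the \emph{height}, and we call the points of $\RR$ \emph{levels}.
When we compare heights along an arc or a disk in $M$, we do so in a lift.

The group $\Gamma$ acts on $\RR$ by increasing homeomorphisms, and $h$ is equivariant.
It follows that
\begin{equation}
\label{Eqn:Roots}
\text{if $x \in \Gamma$ and $x^k$ fixes a level, where $k \geq 1$, then so does $x$.}
\end{equation}
By Novikov's theorem the leaves of $\calF$ are $\pi_1$--injective.
So the stabiliser of a level is the fundamental group of the corresponding leaf.
This leaf is an orientable surface.
It has non-trivial holonomy exactly when the level lies in the frontier of the fixed set of some element of $\Gamma$.
Such levels form a meagre subset of $\RR$.

\begin{definition}
\label{Def:Pants}
Suppose that $\gamma$ is an oriented knot in $M$, with tubular neighbourhood $N(\gamma)$.
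Suppose that $P$ is an oriented pair of pants, properly embedded in the exterior of $\gamma$.
We call the components of $\bdy P$, with the boundary orientation, the \emph{cuffs}.
We say that $P$ is a \emph{$k$--fold pair of pants on $\gamma$} if each cuff is homotopic in $N(\gamma)$ to $\gamma^k$.
We say that $P$ is \emph{non-abelian} if the image of $\pi_1(P)$ in $\Gamma$ is non-abelian.
\end{definition}

We extend $P$ radially across $N(\gamma)$.
So the interior of $P$ is embedded in $M - \gamma$, and each cuff is a $k$--fold cover of $\gamma$.
Locally there are $3k$ \emph{sheets} of $P$ meeting along $\gamma$.
When we isotope $\gamma$ we carry $P$ along with it.

Until Section~\ref{Sec:Examples} we fix a non-abelian $k$--fold pair of pants $P$ on $\gamma$, with $k \geq 7$.
Note that $\gamma^k$ is non-trivial in $\Gamma$.

\begin{lemma}
\label{Lem:NoCommon}
Suppose that $a$ is a properly embedded arc in $P$ joining distinct cuffs.
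Lift $a$ to $\cover{M}$.
Let $x$ and $y$ be the conjugates of $\gamma$ that translate the lifts of $\gamma$ at the two ends of $a$.
Then no level is fixed by both $x$ and $y$.
\end{lemma}

\begin{proof}
The elements $x^k$ and $y^k$ generate the image of $\pi_1(P)$.
After exchanging $x$ and $y$ if necessary, the third cuff gives a conjugate $z$ of $\gamma$ with $x^k y^k z^k = 1$.
Suppose that $x$ and $y$ fix a level.
By~\eqref{Eqn:Roots} so does $z$.
Thus all three lie in the fundamental group of an orientable surface.
Such a group is residually free~\cite{Baumslag62}.
Lyndon and Sch\"utzenberger~\cite{LyndonSchutzenberger62} prove that, in a free group, elements satisfying $x^k y^k z^k = 1$ with $k \geq 2$ commute.
So $x$ and $y$ commute in $\Gamma$.
This is a contradiction, as $P$ is non-abelian.
\end{proof}

\section{Pulling back the foliation}
\label{Sec:PullBack}

We say that a knot is \emph{generic} if it is transverse to $\calF$ except at finitely many \emph{critical points}, each a strict local maximum or minimum of the height.
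Every knot is isotopic to a generic one.
A knot is \emph{vertical} if it is everywhere transverse to $\calF$.
It is \emph{horizontal} if it lies in a leaf with trivial holonomy.
We now position $P$, and we let $\calG$ denote the singular foliation of $P$ pulled back from $\calF$.
The orientation of $P$ and the co-orientation of $\calF$ orient the leaves of $\calG$.

Suppose first that $\gamma$ is generic.
Near each maximum we rotate the sheets about $\gamma$ until all of them point downwards.
Near each minimum we make all of them point upwards.
We then put the rest of $P$ in general position.
So $\calG$ has finitely many centres and saddles in the interior of $P$.
It has a \emph{half-centre} at each point of $\bdy P$ lying over a critical point of $\gamma$: the nearby leaves are small arcs cutting off that point.
Elsewhere $\calG$ is transverse to $\bdy P$.
After a small perturbation, the critical points of $\gamma$ and the interior singularities lie in distinct leaves of $\calF$, all with trivial holonomy.

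Suppose instead that $\gamma$ is horizontal, lying in the leaf $L$.
We take $N(\gamma)$ to be foliated as a product, by annuli.
So $L$ meets $\bdy N(\gamma)$ in two longitudes.
Since $k > 1$, the cuffs are not parallel to these.
We straighten the cuffs on $\bdy N(\gamma)$ before extending $P$ radially.
Now $\bdy P$ is tangent to $\calG$, and each cuff contains a positive even number of \emph{half-saddles}.
At each of these a separatrix enters the interior of $P$, running in $L$.
The separatrices at successive half-saddles leave $\gamma$ on opposite sides in $L$.
We arrange that the interior singularities are centres and saddles, lying in leaves other than $L$ and with trivial holonomy.

\begin{lemma}
\label{Lem:Compact}
In both positions, every non-singular leaf of $\calG$ is either a circle, or an arc each of whose ends is at a saddle or on $\bdy P$.
\end{lemma}

\begin{proof}
Suppose not.
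Since $P$ is planar, the Poincar\'e--Bendixson theorem gives a leaf that spirals onto a closed leaf, or onto a cycle of singularities and separatrices.
Call this limit $c$.
The spiralling shows that $\calF$ has non-trivial holonomy along $c$.
So $c$ contains no singularities.
Thus $c$ is a simple closed curve in the interior of $P$, and so is a simple closed curve in a leaf $L'$ of $\calF$.

As it has non-trivial holonomy, $c$ is essential in $M$, and thus in $P$.
Hence it is parallel to a cuff.
So $c$ represents $x^{\pm k}$, where $x$ is a conjugate of $\gamma$.
By~\eqref{Eqn:Roots} the element $x$ lies in $\pi_1(L')$.
However, an essential simple closed curve in an orientable surface is never a proper power.
\end{proof}

We say that a properly embedded arc in $P$ is \emph{inessential} if it cuts off a disk.
Suppose that $a$ and $a'$ are essential arcs, each having both of its ends on a single cuff.
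If the two cuffs are different then $a$ meets $a'$.
We will use this twice.

\begin{lemma}
\label{Lem:NotVertical}
The knot $\gamma$ is not isotopic to a vertical knot or to a horizontal knot.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is vertical.
All three cuffs run along $\gamma$ in the same direction.
So the leaves of $\calG$ point into $P$ along all of $\bdy P$, or point out along all of $\bdy P$.
Thus no leaf is an arc with both ends on $\bdy P$.
Since only finitely many leaves end at saddles, this contradicts Lemma~\ref{Lem:Compact}.

Suppose that $\gamma$ is horizontal, lying in $L$.
By Lemma~\ref{Lem:Compact}, the separatrices leaving the half-saddles form disjoint arcs, which join the half-saddles in pairs.
Suppose that one of these joins distinct cuffs.
Lift it to $\cover{M}$.
The lifts of $\gamma$ at its two ends then lie at a single level, contrary to Lemma~\ref{Lem:NoCommon}.
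So each arc has both of its ends on one cuff.
Therefore some of the arcs are inessential.

Let $a$ be an innermost inessential arc.
It joins successive half-saddles.
So it leaves $\gamma$ on one side in $L$, and returns on the other.
Since $a$ is inessential, it lifts to an arc with both ends on a single lift $\cover{\gamma}$.
This arc lies in the plane covering $L$, and its interior misses $\cover{\gamma}$.
But $\cover{\gamma}$ separates that plane, a contradiction.
\end{proof}

\section{Bigons and tunnels}
\label{Sec:Bigons}

Among the generic knots in the isotopy class of $\gamma$, we choose one with the least number $m$ of maxima.
We position $P$ as in Section~\ref{Sec:PullBack}.
By Lemma~\ref{Lem:NotVertical} we have $m \geq 1$.

The critical points cut $\gamma$ into $2m$ \emph{legs}.
The half-centres cut each cuff into $2mk$ \emph{edges}.
A level is \emph{regular} if the corresponding leaf of $\calF$ has trivial holonomy and contains no critical point of $\gamma$ and no singularity of $\calG$.
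The regular levels are dense and $\Gamma$--invariant.
By Lemma~\ref{Lem:Compact}, each point of $\bdy P$ at a regular level is the end of a leaf of $\calG$ which is a properly embedded arc.
We call such a leaf a \emph{level arc}.
Distinct level arcs are disjoint in $P$.

A \emph{cap} is a closed sub-arc of $\gamma$ that contains exactly one critical point, a maximum, and whose ends lie at a single regular level.
We call the ends the \emph{feet} of the cap.
We define \emph{cups} in the same way, using minima.
We borrow the next two names from~\cite{SchleimerSegerman20}.

\begin{definition}
A \emph{max-bigon} for a cap $c$ is a disk in $P$ bounded by a level arc and by an arc of $\bdy P$ that maps homeomorphically to $c$.
A \emph{min-bigon} for a cup is defined similarly.
A \emph{tunnel} between caps $c$ and $c'$ is a rectangle in $P$ with two opposite sides being level arcs, and with the other two being arcs of $\bdy P$ that map homeomorphically to $c$ and to $c'$.
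\end{definition}

These disks may contain interior singularities.

\begin{definition}
A cap $c$ is \emph{loose} if there are caps $c_0, c_1, \ldots, c_r = c$ so that $c_0$ has a max-bigon and, for each $i > 0$, there is a tunnel between $c_{i-1}$ and $c_i$.
We call this a \emph{chain} of \emph{length} $r$.
\end{definition}

\begin{lemma}
\label{Lem:Shrink}
Suppose that $c' \subset c$ are caps.
\begin{enumerate}
\item If $D$ is a max-bigon for $c$, then $D$ contains a max-bigon for $c'$.
The same holds for cups and min-bigons.
\item If $c$ has a chain of length $r$, then $c'$ has a chain of length at most $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $c' \neq c$.
The level arc entering $D$ at one foot of $c'$ cannot leave $D$.
So it ends at the only other point of $\bdy D$ at its height: the other foot of $c'$.
This proves (1).

Similarly, consider a tunnel between $c$ and $c_{r-1}$.
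The level arcs entering it at the feet of $c'$ either coincide, giving a max-bigon, or they bound a tunnel from $c'$ to a cap contained in $c_{r-1}$.
So (2) follows by induction.
\end{proof}

Suppose that $b$ is an arc of $\gamma$ containing exactly one maximum and one minimum.
Suppose that we can isotope $b$, relative to the rest of $\gamma$, to an arc $b'$ in a leaf with trivial holonomy.
If the ends of $b$ are distinct, then $\gamma$ arrives at $b'$ and departs from $b'$ travelling in the same vertical direction.
So we can tilt $b'$ to obtain a generic knot with $m - 1$ maxima.
If the ends of $b$ coincide, then we obtain a horizontal knot.
Both are impossible.
We refer to this contradiction as a \emph{cancellation}.

\begin{lemma}
\label{Lem:Disjoint}
A loose cap is disjoint from every cup that has a min-bigon.
\end{lemma}

\begin{proof}
Suppose that $c_0, \ldots, c_r = c$ is a chain, that $d$ is a cup with a min-bigon, and that $c$ meets $d$.
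Choose these to minimise $r$.
By Lemma~\ref{Lem:Shrink}(1) we may shrink $d$ until $c \cap d$ consists of one or two common feet.
(Two is only possible when $m = 1$.)
Let $E$ be the min-bigon for $d$.
Minimality and Lemma~\ref{Lem:Shrink}(2) give the following.
\begin{enumerate}
\item[(i)] If $i < j$ then $c_j$ is not contained in $c_i$. Thus neither foot of $c_j$ lies in $c_i$.
\item[(ii)] If $i < r$ then $c_i$ is disjoint from $d$.
\end{enumerate}
Let $D$ be the max-bigon for $c_0$, with level arc $\alpha$.
Let $R_i$ be the tunnel between $c_{i-1}$ and $c_i$.

Suppose that $r > 0$.
We will remove $c_0$ from the chain by an isotopy.
Along $c_0$, the disks $D$ and $R_1$ lie in different sheets.
Let $c^*$ be a copy of $c_0$ pushed slightly into $R_1$, with its ends on the level arcs of $R_1$.
The union of $D$ with the strip between $c_0$ and $c^*$ is a disk $Q$, embedded in $M$ and meeting $\gamma$ exactly in $c_0$.
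The boundary of $Q$ consists of $c^*$ and an arc $\alpha^*$ lying in a leaf.
Here $\alpha^*$ is $\alpha$ extended by short pieces of the level arcs of $R_1$.
The disk $Q$ meets the leaf transversely, and from above, along $\alpha^*$.

We perform an ambient isotopy, supported near $Q$, that carries $c^*$ across $Q$ to $\alpha^*$.
This pushes $c_0$ ahead of it.
We arrange that $\gamma$ comes to rest just below $\alpha$, with a single maximum in place of the old one.
So $\gamma$ is still generic, with $m$ maxima.
What remains of $R_1$ is now a max-bigon for (the image of) $c_1$.
It again meets the leaf transversely, and from above, along its level arc.

By (i) and (ii), the level arcs of $R_2, \ldots, R_r$ and of $E$ have no ends on $c_0$.
So they miss $Q$, and we keep them out of the support of the isotopy.
Thus the images of these disks are again tunnels and a min-bigon.
We now have a chain of length $r - 1$, still satisfying (i) and (ii).
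The image of $P$ need not be in general position.
However, the isotopy just described only uses the given disks, so we may repeat it.

After $r$ steps, $c$ has a max-bigon.
This and $E$ are embedded in $M$ and meet only in the common feet of $c$ and $d$.
Isotoping $c \cup d$ across the two bigons gives a cancellation.
\end{proof}

Suppose that $e$ is an edge.
Consider the level arcs starting on $e$.
Those near the top of $e$ cut off max-bigons, and those near the bottom cut off min-bigons.
Let $v(e)$ be the infimum of the levels of the former kind.
Let $u(e)$ be the supremum of the levels of the latter kind.
By Lemma~\ref{Lem:Shrink}(1), every regular level of $e$ above $v(e)$ gives a max-bigon, and every one below $u(e)$ gives a min-bigon.
So $u(e) \leq v(e)$.

\begin{lemma}
\label{Lem:Good}
For every edge $e$ we have $u(e) < v(e)$.
\end{lemma}

\begin{proof}
Suppose that $u(e) = v(e)$.
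Let $z$ be the point of $e$ at this level.
The level arcs starting just above $z$ end on one neighbour of $e$.
Those starting just below $z$ end on the other.
So, by Lemma~\ref{Lem:Compact}, the leaf of $\calG$ starting at $z$ ends at a saddle.
There is no other singularity in this leaf of $\calF$.
No separatrix returns to the saddle, as otherwise the arcs just above and just below $z$ would end on the same edge.

Thus the two separatrices adjacent to the one from $z$ end on the two neighbours of $e$.
Together they form an arc $\alpha$, lying in a leaf with trivial holonomy.
The arc $\alpha$ cuts a disk $D$ off of $P$: the closure of the union of the bigons starting on $e$.
The arc $D \cap \bdy P$ contains exactly one maximum and one minimum.

Suppose that the two ends of this arc overlap, in $\gamma$, in more than a point.
Then a cap with a max-bigon meets a cup with a min-bigon, contrary to Lemma~\ref{Lem:Disjoint}.
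So $D$ is embedded in $M$, except that its two corners may be identified.
Isotoping across $D$ gives a cancellation.
\end{proof}

We call a point of $e$ \emph{good} if its level is regular and lies strictly between $u(e)$ and $v(e)$.
Good points exist, and they come arbitrarily close to the level $u(e)$.

\begin{lemma}
\label{Lem:Essential}
The level arc starting at a good point is essential.
\end{lemma}

\begin{proof}
Choose one good point on each edge, including the given point.
Suppose that one of the resulting level arcs cuts off a disk.
Choose an innermost such disk $D$, cut off by the arc starting at the chosen point $z$.
Then the interior of $D \cap \bdy P$ contains no chosen point, and so contains no entire edge.
On the other hand, its ends are at the same height.
So it contains exactly one half-centre.
Thus $D$ is a max-bigon or a min-bigon, and $z$ is not good.
\end{proof}

Finally, suppose that $p$ is a maximum of a lift of $\gamma$ to $\cover{M}$.
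We define $\theta(p)$ to be the infimum of the levels of the feet of the loose caps at $p$.
Small caps have max-bigons, so $\theta(p) < h(p)$.
The function $\theta$ is equivariant.
By Lemma~\ref{Lem:Shrink}(2), every regular level between $\theta(p)$ and $h(p)$ gives a loose cap at $p$.
By Lemma~\ref{Lem:Disjoint} we have
\begin{equation}
\label{Eqn:Floor}
u(e) \leq \theta(p) \quad \text{for every edge $e$ ending at $p$, in every sheet.}
\end{equation}

\section{Proof of the obstruction}
\label{Sec:Obstruction}

\begin{theorem}
\label{Thm:Obstruction}
Let $M$ be a closed, connected, oriented three-manifold.
Suppose that $\gamma$ is a knot in $M$, and that $P$ is a non-abelian $k$--fold pair of pants on $\gamma$, where $k \geq 7$.
Then $M$ has no co-orientable $\RR$--covered foliation.
\end{theorem}

\begin{proof}
Suppose that $\calF$ is such a foliation.
We position $\gamma$ and $P$ as in Section~\ref{Sec:Bigons}.
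Choose one good point on each edge, and call it a \emph{marker}.
We call the level arcs starting at markers the \emph{marked arcs}.
They are essential, by Lemma~\ref{Lem:Essential}.

\subsection{A long band}
At most one cuff is joined to itself by a marked arc.
Choose a cuff which is not.
The marked arcs starting on it fall into at most two parallel families, according to the cuff on which they end.
The markers of each family are consecutive.
So we obtain consecutive edges $e_1, \ldots, e_N$, with
\[
N \geq mk \geq 4m + 3,
\]
whose marked arcs $\alpha_1, \ldots, \alpha_N$ are parallel and join distinct cuffs.
We number these in the direction of the boundary orientation.
Let $B$ be the rectangle between $\alpha_1$ and $\alpha_N$ that contains the other $\alpha_i$.

Let $e'_i$ be the edge containing the far end of $\alpha_i$.
We direct both of the sides of $B$ in $\bdy P$ from $\alpha_1$ towards $\alpha_N$.
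With respect to these directions, each edge meeting $B$ has a \emph{type}: ascending or descending.
The height increases towards the same side of a level arc at both of its ends.
So a level arc crossing $B$ joins edges of the same type.

\begin{claim}
\label{Clm:Match}
The edges $e'_1, \ldots, e'_N$ are consecutive.
For $1 < i < N$, the level arc from any good point of $e_i$ ends on $e'_i$, and the level arc from any good point of $e'_i$ ends on $e_i$.
\end{claim}

\begin{proof}
The edges $e'_i$ and $e'_{i+1}$ have opposite types.
So, if they are not consecutive, there are at least two entire edges between them.
Let $f$ and $f^*$ be the first two of these, in order.
Their marked arcs are essential and are trapped between $\alpha_i$ and $\alpha_{i+1}$.
So each of them crosses $B$, and ends on $e_i$ or on $e_{i+1}$.
Comparing types, the arc from $f$ ends on $e_{i+1}$ and the arc from $f^*$ ends on $e_i$.
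Thus the two arcs cross, a contradiction.

Now take a good point of $e_i$ or of $e'_i$.
Its level arc is essential and is trapped between $\alpha_{i-1}$ and $\alpha_{i+1}$.
So it crosses $B$.
Only one of the three edges available to it has the correct type.
\end{proof}

Lift $B$ to $\cover{M}$.
Suppose that $1 < i < N - 1$, and that $e_i$ and $e_{i+1}$ meet at a maximum $p$.
Then $e'_i$ and $e'_{i+1}$ also meet at a maximum, say $q$.
We say that $p$ and $q$ are \emph{matched}.

\begin{claim}
\label{Clm:Equal}
If $p$ and $q$ are matched then $\theta(p) = \theta(q)$.
\end{claim}

\begin{proof}
Let $t$ be any regular level with $\theta(p) < t < h(p)$.
So the cap $c$ at $p$, with feet at level $t$, is loose.
By~\eqref{Eqn:Floor} and Lemma~\ref{Lem:Good}, there are good points on $e_i$ and on $e_{i+1}$ below the level $t$.
By Claim~\ref{Clm:Match}, their level arcs end on $e'_i$ and on $e'_{i+1}$.
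So they bound a rectangle $R \subset B$ whose only half-centres are $p$ and $q$.

If $h(q) \leq t$ then $\theta(q) < t$.
Otherwise there is a cap $c'$ at $q$ with feet at level $t$.
Both $c$ and $c'$ lie in the sides of $R$.
The level arcs entering $R$ at the feet of $c'$ cannot leave $R$.
So they give either a max-bigon for $c'$ or a tunnel from $c'$ to $c$.
In both cases $c'$ is loose, and so $\theta(q) \leq t$.

Letting $t$ decrease, we find that $\theta(q) \leq \theta(p)$.
Claim~\ref{Clm:Match} is symmetric, so the same argument gives the opposite inequality.
\end{proof}

\subsection{A common fixed level}
Let $\cover{\gamma}$ be the lift of $\gamma$ containing the $e_i$.
Let $x \in \Gamma$ be the conjugate of $\gamma$ that translates $\cover{\gamma}$.
The edges $e'_i$ lie in $g \cover{\gamma}$, for some $g \in \Gamma$.
This lift is translated by $y = g x g^{-1}$.

Let $(p_i)_{i \in \ZZ}$ be the maxima of $\cover{\gamma}$, in order.
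So $p_{i+m} = x(p_i)$.
We define
\[
a_i = \theta(p_i) \quad \text{and} \quad A_i = \max \{ a_i, a_{i+1}, \ldots, a_{i+m-1} \}.
\]
Thus $a_{i+m} = x(a_i)$ and $A_{i+m} = x(A_i)$.

\begin{claim}
\label{Clm:Sign}
The sign of $x(A_i) - A_i$ is independent of $i$.
\end{claim}

\begin{proof}
To pass from $A_i$ to $A_{i+1}$ we replace $a_i$ by $x(a_i)$.
As $x(a_i) \leq x(A_i)$, we have $A_{i+1} \leq \max \{ A_i, x(A_i) \}$.
If $a_i = A_i$ then $A_{i+1} \geq x(A_i)$; otherwise $A_{i+1} \geq A_i$.
So $A_{i+1}$ lies in the closed interval between $A_i$ and $x(A_i)$.
If $x$ fixes $A_i$ then this interval is a point.
If not then, being increasing, $x$ moves all points of the interval in the same direction.
\end{proof}

There are $N - 3 \geq 4m$ half-centres between $e_2$ and $e_{N-1}$.
So there are at least $2m$ consecutive matched maxima.
We may take these to be $p_0, \ldots, p_{2m-1}$.

The boundary orientation of $P$ runs along the two sides of $B$ in opposite directions.
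Also, it agrees with the orientation of $\gamma$ on both cuffs.
So the matching reverses order.
That is, there is an integer $l$ so that $p_i$ is matched with $g(p_{l-i})$, for $0 \leq i < 2m$.
By Claim~\ref{Clm:Equal} we have $a_i = g(a_{l-i})$ for these $i$.
Set $j = l - 2m + 1$.
Taking maxima over the first $m$ indices, and then over the last $m$, gives
\[
A_0 = g(x(A_j)) \quad \text{and} \quad x(A_0) = g(A_j).
\]
Since $g$ is increasing, the sign of $x(A_0) - A_0$ is the negative of the sign of $x(A_j) - A_j$.
By Claim~\ref{Clm:Sign} both are zero.

So $x$ fixes $A_0$ and $A_j$.
Thus $y$ fixes $g(A_j) = A_0$.
Since $\alpha_1$ joins distinct cuffs, this contradicts Lemma~\ref{Lem:NoCommon}.
\end{proof}

\section{Examples}
\label{Sec:Examples}

We require two results of Myers~\cite[Theorem~1.1 and Lemma~2.1]{Myers93}.
A compact orientable three-manifold, other than a ball, is \emph{excellent} if it is irreducible, boundary-irreducible, anannular, and atoroidal, and it contains a two-sided properly embedded incompressible surface.
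\begin{itemize}
\item
Suppose that $J$ is a compact one-manifold, properly embedded in a compact, connected, orientable three-manifold.
Suppose that $J$ meets each boundary sphere at least twice.
Then $J$ is homotopic, relative to its boundary, to a one-manifold with excellent exterior.
\item
Suppose that $X'$ is the result of cutting $X$ along a connected, two-sided, properly embedded surface of negative Euler characteristic.
Suppose that $X'$ is excellent.
Suppose that the two copies of the surface, and the closure of their complement in $\bdy X'$, are incompressible in $X'$.
Then $X$ is excellent.
\end{itemize}

\begin{theorem}
\label{Thm:Examples}
For every $n \geq 1$ there are infinitely many closed orientable hyperbolic three-manifolds, with first Betti number $n$, that admit a co-orientable taut foliation but admit no $\RR$--covered foliation.
\end{theorem}

\begin{proof}
Let $W$ be the connected sum of $n + 1$ copies of $S^2 \times S^1$.
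Let $\Sigma$ be a non-separating sphere $S^2 \times \{\mathrm{pt}\}$ in the first summand.
Let $K_0$ be a closed three-strand braid in that summand, with one component.
So $K_0$ crosses $\Sigma$ three times, always in the same direction.

Cut $W$ along $\Sigma$.
Apply the first result of Myers to the three resulting arcs, and then reglue.
We obtain a knot $K$, homotopic to $K_0$ relative to $K_0 \cap \Sigma$.
Let $X$ be the exterior of $K$, and let $\lambda$ be the meridian of $K$.
Then $P = \Sigma \cap X$ is a pair of pants whose three cuffs are coherently oriented copies of $\lambda$.

The manifold $X'$ obtained by cutting $X$ along $P$ is excellent.
Its boundary is an incompressible surface of genus two.
This is made of two copies of $P$ and three annuli, meeting along essential curves.
So $P$ is incompressible in $X$ and, by the second result of Myers, $X$ is excellent.
By Thurston's theorem~\cite{Thurston82} the interior of $X$ is hyperbolic, with one cusp.

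Suppose that $s$ is a slope on $\bdy X$ meeting $\lambda$ exactly $k \geq 14$ times.
Let $M$ be the Dehn filling of $X$ along $s$, and let $\gamma$ be the core of the filling.
Then, for one orientation of $\gamma$, the surface $P$ is a $k$--fold pair of pants on $\gamma$.
We now apply the hyperbolic Dehn filling theorem~\cite[Chapter~5]{Thurston78}.
For all but finitely many $s$ the manifold $M$ is hyperbolic.
As $s$ tends to infinity, the holonomy representations converge to that of $X$, and the length of $\gamma$ tends to zero.
So, after discarding finitely many more slopes, the two free generators of $\pi_1(P)$ do not commute in $\pi_1(M)$.
That is, $P$ is non-abelian.
Also, by Mostow rigidity, we obtain infinitely many distinct manifolds.

The surface $P$ shows that $3\lambda = 0$ in $H_1(X; \ZZ)$.
Thus $X$ and $W$ have the same first homology with coefficients in $\mathbb{Q}$ or in $\ZZ/2$.
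The slope $s$ represents $\pm k [K]$, which is non-zero in $H_1(W; \mathbb{Q})$.
So $M$ has first Betti number $n$.
Gabai~\cite[Theorem~5.5]{Gabai83} proves that a closed, oriented, irreducible three-manifold with positive first Betti number has a co-orientable taut foliation.
This applies to $M$.

By Theorem~\ref{Thm:Obstruction}, the manifold $M$ has no co-orientable $\RR$--covered foliation.
It remains to exclude an $\RR$--covered foliation $\calF$ which is not co-orientable.
Let $w \colon \pi_1(M) \to \ZZ/2$ be the obstruction to co-orienting $\calF$.
Let $M'$ be the corresponding double cover.
So $\calF$ lifts to a co-orientable $\RR$--covered foliation of $M'$.
Since $\lambda$ is trivial in $H_1(X; \ZZ/2)$, the homomorphism $w$ vanishes on $\pi_1(P)$.
So $P$ has a lift $P'$ in $M'$, which is again non-abelian.
There are two cases.
\begin{itemize}
\item
Suppose that $w(\gamma) = 1$.
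Then $\gamma$ has connected preimage $\gamma'$.
Also $k$ is even, as $k \, w(\gamma) = w(\lambda) = 0$.
So $P'$ is a $(k/2)$--fold pair of pants on $\gamma'$.
\item
Suppose that $w(\gamma) = 0$.
Then $w$ vanishes on $\pi_1(\bdy X)$.
The image of $H_1(\bdy X \cup P)$ in $H_1(X; \ZZ/2) \cong H_1(W; \ZZ/2)$ equals the image of $H_1(K_0 \cup \Sigma)$.
This is generated by $[K]$, because $K_0$ winds an odd number of times about the first summand.
So $w$ vanishes on all loops in $N(\gamma) \cup P$, and this union lifts to $M'$.
Thus $P'$ is a $k$--fold pair of pants on a lift of $\gamma$.
\end{itemize}
Since $k/2 \geq 7$, in both cases $M'$ contradicts Theorem~\ref{Thm:Obstruction}.
\end{proof}

\end{document}
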